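\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\def\bbR{\mathbb{R}}
\def\bbE{\mathbb{E}}
\def\eps{\varepsilon}
\def\calN{\mathcal{N}}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\law}{law}

\title{Deterministic Width, Roundness, and Heaviest Crossings\\ in $O(n^{1+\eps})$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.5in}

\begin{abstract}
Consider $n$ red and blue segments in the plane, where segments of the
same color are disjoint and each segment carries a semialgebraic weight
function of constant complexity. The heaviest crossing problem asks for
the red--blue crossing at which the sum of the two weights is largest.
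There may be $\Theta(n^2)$ crossings, and searching them is the
bottleneck of several classical geometric optimization problems. We
solve the problem deterministically in $O(n^{1+\eps})$ time, for any
fixed $\eps>0$ and arbitrary real input.

As a consequence, we obtain exact deterministic $O(n^{1+\eps})$-time
algorithms for the width of a point set in $\bbR^3$, the minimum-width
annulus of a planar point set, the longest segment in a simple polygon,
and the penetration depth of two convex polytopes in $\bbR^3$. The best
previous bound known to us for each of these problems is
$O(n^{3/2+\eps})$ expected time; for the first three it is due to
Agarwal and Sharir (1996). We can also test whether one polyhedral
terrain lies above another in $O(n^{1+\eps})$ time, where the previous
exponent was $4/3$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Fix a semialgebraic function $w:\bbR^k\times\bbR^2\to\bbR$. A
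\emph{weighted segment} is a relatively open, possibly unbounded segment
$s$ in the plane together with a vector $\theta_s\in\bbR^k$. Its weight
at a point $x\in s$ is $w_s(x)=w(\theta_s,x)$. We are given $n$ weighted
segments, each red or blue, such that any two of the same color are
disjoint. A \emph{crossing} is a point $x$ shared by a red segment $r$
and a blue segment $b$ that are not parallel. Its weight is
$W(r,b)=w_r(x)+w_b(x)$. The \emph{heaviest crossing problem} is to find
a crossing of maximum weight.

This is one of many problems in which an optimal value must be found
among quadratically many implicitly given candidates. The best known of
them is planar distance selection, for which a long line of work led to
a randomized $O(n^{4/3})$-time algorithm of Chan and Zheng~\cite{CZ} and
recently to a deterministic one of Wang~\cite{Wang}. That work
concentrated on logarithmic factors, since the exponent $4/3$ is shared
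with Hopcroft's problem (deciding whether one of $n$ points lies on one
of $n$ lines), where it is optimal for partitioning
algorithms~\cite{Erickson}. Wang~\cite{Wang} notes that no matching lower
bound is known for distance selection. More generally, one would like to
know for which of these problems a superlinear exponent is really needed.

Three prominent examples are the \emph{width} of a point set in
$\bbR^3$, the \emph{minimum-width annulus} (or \emph{roundness}) of a
planar point set, and the longest segment, or \emph{biggest stick}, in a
simple polygon. In each of them the optimum occurs at a vertex of the
overlay of two planar maps, and the difficult vertices are the
crossings. Examining all crossings takes quadratic time; see Houle and
Toussaint~\cite{HT} for the width. Chazelle and Sharir~\cite{CS} found a
slightly subquadratic algorithm for the biggest stick. Using parametric
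search, Chazelle, Edelsbrunner, Guibas, and Sharir~\cite{CEGS93} computed
the width in $O(n^{8/5+\eps})$ time, and Agarwal, Sharir, and
Toledo~\cite{AST} obtained the same bound for the other two problems.

Randomization gave better exponents. Agarwal, Aronov, and
Sharir~\cite{AAS} solved all three problems in $O(n^{17/11+\eps})$
expected time, and Agarwal and Sharir~\cite{AS} in $O(n^{3/2+\eps})$
expected time. The latter bound was extended to the penetration depth of
two convex polytopes~\cite{AGHRS}. Linear weights arise when two
polyhedral terrains are compared, and for that problem an
$O(n^{4/3+\eps})$ bound is known~\cite{CEGS94}. We are not aware of any
later improvement of these exponents.

\paragraph{Our result.}
We show that all of these exponents can be brought arbitrarily close to
$1$, without randomization and without parametric search.

\begin{theorem}
\label{thm:main}
For every fixed semialgebraic function $w$ and every fixed $\eps>0$, the
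heaviest crossing problem on $n$ segments can be solved in
$O(n^{1+\eps})$ deterministic time.
\end{theorem}

The consequences are listed below. The algorithms are exact and work in
the real RAM, with no dependence on the spread or the bit length of the
input. The hidden constants grow very rapidly as $\eps\to0$.

\begin{center}
\begin{tabular}{lll}
\hline
Problem & Previous bound & New bound\\
\hline
Width in $\bbR^3$ & $O(n^{3/2+\eps})$ \cite{AS} & $O(n^{1+\eps})$\\
Minimum-width annulus & $O(n^{3/2+\eps})$ \cite{AS} & $O(n^{1+\eps})$\\
Biggest stick & $O(n^{3/2+\eps})$ \cite{AS} & $O(n^{1+\eps})$\\
Penetration depth in $\bbR^3$ & $O(n^{3/2+\eps})$ \cite{AGHRS} & $O(n^{1+\eps})$\\
Comparing two terrains & $O(n^{4/3+\eps})$ \cite{CEGS94} & $O(n^{1+\eps})$\\
\hline
\end{tabular}
\end{center}

We do not improve the exponent of planar distance selection or of
Hopcroft's problem. In fact, two natural relaxations of
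Theorem~\ref{thm:main} would capture the latter. Take points $(x_i,y_i)$
with distinct abscissae and lines $y=a_jx+c_j$ with distinct slopes, and
let the red segments be the lines $x=x_i$. If blue segments were allowed
to cross each other, we could use the input lines with weight $0$ and
give the $i$-th red line the weight $-(y-y_i)^2$. The maximum is then $0$
exactly when there is an incidence. Alternatively, use the blue lines
$y=a_j$ with weight $-c_j$, and the red weights $y_i-x_iy$. The crossings
now have weights $y_i-a_jx_i-c_j$, so an incidence can be detected by
$O(\log n)$ selections of a crossing of \emph{given rank}.

\subsection{Our techniques}

A standard decomposition reduces the problem to \emph{grids}, in which
every red segment crosses every blue segment. We search a grid by
prune-and-search. We regard the segments as points of a parameter space,
divide each color into a constant number $M$ of classes, and enclose each
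class in a cell. We pick one representative per class and let $t$ be the
largest weight of a crossing of representatives. A pair of classes is
pruned if their cells cannot produce a weight larger than $t$. We will
show that the surviving pairs can be covered by a few small subgrids.

\paragraph{The bottleneck.}
Such a cover exists unless the surviving pairs contain a large
\emph{spread} graph, that is, a graph whose edges do not concentrate on
any small vertex set. In Hopcroft's problem the point--line incidences
may form such a graph. We must rule this out for grids. The difficulty is
that the graph can be very sparse, so information about a typical
red--blue pair seems to say nothing about a typical edge.

\paragraph{Our solution to the bottleneck.}
Lift the segments to curves in $\bbR^3$ so that a crossing is lighter
than the threshold exactly when the red curve passes below the blue
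curve. We use the polynomial ham-sandwich theorem to find a surface of
constant degree that passes between the two curves at a constant fraction
of all crossings. Define the \emph{level} of a point by counting the
sheets of this surface below it. At a random crossing, the blue level
then exceeds the red level by a constant on average.

To transfer this to the edges of a sparse graph, we prove a \emph{mixing
theorem} (Theorem~\ref{thm:mixing}). It finds a constant fraction of the
edges on which either endpoint is nearly independent of the approximate
position of the other. The level along a curve changes only a constant
number of times, so it is essentially determined by the curve and the
approximate position of the crossing. Hence the average red level and the
average blue level are almost the same for a random edge as for a random
pair. This gives a \emph{certificate theorem}
(Theorem~\ref{thm:certificate}): a constant fraction of the edges are
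light for a common reason of constant description complexity. Almost all
cells respect such a reason, so these edges could not have survived.

Levels with respect to an algebraic surface were used by Aronov and
Sharir~\cite{ArS} to eliminate depth cycles among lines, building on the
polynomial partitioning method of Guth and Katz~\cite{GK}. The mixing
theorem is related to the Pach--Tardos problem on ordered
forests~\cite{PT}, and can be seen as a two-sided version of the block
argument of Kor\'andi, Tardos, Tomon, and Weidert~\cite{KTTW}. Its proof
averages entropy over scales, as in~\cite{HS,Tao}.

\paragraph{Outline.}
Section~\ref{sec:prelim} collects the known tools and defines grids and
spread graphs. Sections~\ref{sec:mixing} and~\ref{sec:certificate} prove
the mixing theorem and the certificate theorem.
Section~\ref{sec:algorithm} gives the algorithm for
Theorem~\ref{thm:main}, and Section~\ref{sec:applications} derives the
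applications.

\section{Preliminaries}
\label{sec:prelim}

We assume $0<\eps\le1/2$. A set has \emph{complexity} at most $C$ if it
is a Boolean combination of sign conditions on at most $C$ polynomials of
degree at most $C$. By quantifier elimination~\cite{BPR}, a first-order
formula of bounded size defines a set of bounded complexity, whatever the
values of its real parameters. For the same reason, a sentence of bounded
size can be decided in $O(1)$ time in the real RAM. Finitely many weight
formulas can be merged into one function $w$ by adding a coordinate to
$\theta$, and we assign the value $0$ wherever a formula is undefined.

We use two published results. The first is the polynomial ham-sandwich
theorem.

\begin{lemma}[\cite{ST,GK}]
\label{lem:ham}
Given at most $\binom{D+3}{3}-1$ finitely supported probability
distributions on $\bbR^3$, there is a nonzero polynomial $f$ of degree at
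most $D$ such that $\{f>0\}$ and $\{f<0\}$ have probability at most $1/2$
under each of them.
\end{lemma}

The second is Matou\v{s}ek's partition theorem~\cite{Mat}, applied after
the Veronese map of degree $C$ as in~\cite{AM}. The cells below are the
preimages of his relatively open simplices.

\begin{lemma}[\cite{Mat,AM}]
\label{lem:partition}
For all $k$ and $C$ there are constants $d$ and $A$ with the following
property. Let $M\ge2$ be a constant. Any set of $n\ge2M$ points in
$\bbR^{k+2}$ can be partitioned, in $O(n)$ deterministic time, into at
most $M$ classes of size at most $4n/M$, each contained in a semialgebraic
\emph{cell} of constant complexity, so that every polynomial of degree at
most $C$ has constant sign on all but at most $AM^{1-1/d}$ cells.
\end{lemma}

\subsection{Grids}

Let $Q$ be a convex quadrilateral, with its sides named left, top, right,
and bottom in cyclic order. A \emph{red chord} is a closed weighted
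segment joining interior points of the left and right sides. A \emph{blue
chord} similarly joins the bottom and top sides. The chords of either
color are parametrized by $\Omega=(0,1)^2\times\bbR^k$. Any red chord $r$
crosses any blue chord $b$ at exactly one point, so $W(r,b)$ is a
semialgebraic function on all of $\Omega\times\Omega$.

\begin{definition}[Grid]
A \emph{grid} $(R,B)$ in $Q$ consists of a finite set $R$ of pairwise
disjoint red chords and a finite set $B$ of pairwise disjoint blue
chords. Its \emph{size} is $|R|+|B|$.
\end{definition}

The chords of $R$ are linearly ordered from bottom to top, and every blue
chord meets them in this order. Likewise, $B$ is ordered from left to
right. The next lemma is the hereditary segment tree decomposition
of~\cite{CEGS94}. We include a proof that allows degenerate input.

\begin{lemma}
\label{lem:grids}
In $O(n\log^3n)$ time, the heaviest crossing problem on $n$ segments can
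be reduced to the same problem on grids of total size $O(n\log^2n)$.
\end{lemma}

\begin{proof}
Choose coordinates in which no segment is vertical. The abscissae of the
endpoints divide the $x$-axis into $O(n)$ points and open intervals.
Build a balanced binary tree on these, so that each node represents a
vertical slab. The $x$-range of a segment is a disjoint union of
$O(\log n)$ canonical nodes. Call the segment \emph{long} at these nodes,
and \emph{present} at these nodes and their ancestors, of which there are
$O(\log n)$ in total. For every crossing there is a node whose slab
contains it and at which one of its segments is long and the other is
present. By symmetry, consider the long red and present blue segments of
a node, clipped to its slab.

Sort the long red segments vertically. A blue segment that overlaps one
of them collinearly crosses none and is discarded. Every other blue
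segment crosses a contiguous range of them, which we find by binary
search. A second balanced tree splits this range into $O(\log n)$
canonical subsets. Over all nodes we obtain pairs $(R,B)$ of total size
$O(n\log^2n)$ in which every red segment crosses every blue segment
inside the slab.

If $|R|\le2$ or $|B|\le2$, we examine all crossings of the pair.
Otherwise, the part of the slab between the lowest and highest segments
of $R$ is convex, and the segments of $B$ traverse it disjointly from
bottom to top. The two extreme red segments and the two extreme blue
segments therefore bound a convex quadrilateral $Q$. We examine the
$O(|R|+|B|)$ crossings on these four segments. The other segments,
clipped to $Q$, form a grid.
\end{proof}

\subsection{Spread graphs}

For an edge set $E$ and a vertex set $U$, let $E[U]$ be the set of edges
with both endpoints in $U$.

\begin{definition}[Spread Graph]
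A nonempty edge set $E$ on a set of $N$ vertices is \emph{$\eps$-spread}
if $|E[U]|\le(|U|/N)^{1+\eps}|E|$ for every vertex subset $U$.
\end{definition}

\begin{lemma}
\label{lem:touch}
If $E$ is $\eps$-spread on $N$ vertices, then any set $S$ of $h\ge1$
vertices is incident to at most $8(h/N)^{\eps}|E|$ edges.
\end{lemma}

\begin{proof}
Cover the vertices by at most $2N/h$ sets of size at most $h$. The union
of $S$ with any one of them spans at most $(2h/N)^{1+\eps}|E|$ edges.
\end{proof}

\section{Mixing in ordered graphs}
\label{sec:mixing}

This section is purely combinatorial. We write $\Delta(\cdot,\cdot)$ for
total variation distance. Two random variables are
\emph{$\eta$-independent} if their joint distribution is within distance
$\eta$ of the product of their marginals.

\begin{theorem}[Mixing]
\label{thm:mixing}
For all $\eps$ and $0<\eta\le1$ there are constants $q$, $N_0$, and
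$\rho_0>0$ with the following property. Let $R$ and $B$ be linearly
ordered sets with $N=|R|+|B|\ge N_0$, and let $E\subseteq R\times B$ be
$\eps$-spread. Then there is $E'\subseteq E$ with $|E'|\ge\rho_0|E|$,
whose endpoint sets $R'\subseteq R$ and $B'\subseteq B$ can each be
partitioned into at most $q$ nonempty intervals, called \emph{blocks}, so
that the following hold. If $(r,b)$ is uniform in $E'$, and $I$ and $J$
are the blocks containing $r$ and $b$, then
\begin{enumerate}
\item each of $I$ and $J$ takes any given value with probability at most
$\eta$;
\item $r$ and $J$ are $\eta$-independent, and $I$ and $b$ are
$\eta$-independent.
\end{enumerate}
\end{theorem}

\paragraph{Remark.}
The endpoints $r$ and $b$ themselves are far from independent when $E$ is
sparse. The theorem only says that knowing one endpoint exactly reveals
little about the block of the other.
\medskip

For the proof, set $\gamma=\eps^2/128$ and $\xi=\gamma^2\eta/400$. Choose
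an integer $q\ge64/\eps$ with $q^{-\eps/8}\le\gamma\eta/4$. Let $\calN$
be a finite set of distributions on $\{0,\ldots,q-1\}$ such that every
distribution $\sigma$ on this set has a fixed rounding
$\hat\sigma\in\calN$ with $\Delta(\sigma,\hat\sigma)\le\xi$. Choose an
integer $L$ with
\[
\frac{\ln|\calN|}{2L}\le\xi^2
\qquad\text{and}\qquad
32\,q^{-\eps L/2}\le\frac18,
\]
and let $N_0=q^L$.

Cut $R$ into $q^L$ consecutive, possibly empty intervals of size at most
$s=\lceil N/q^L\rceil$. Number them in order, in base $q$, and call the
number of the interval containing $r$ the \emph{address} of $r$. Do the
same for $B$. Let $(r,b)$ be uniform in $E$, and let $i_1\cdots i_L$ and
$j_1\cdots j_L$ be the addresses of $r$ and $b$, most significant digit
first. For $1\le a,c\le L$, define the random distributions
\[
\sigma_a=\law(i_a\mid b,i_{<a}),
\qquad
\tau_c=\law(j_c\mid r,j_{<c}).
\]
We will find positions $a$ and $c$ whose digits define the blocks.

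\subsection{Unpredictable digits}

Call the digit $i_a$ \emph{unpredictable} if
$\sigma_a(i_a)\le q^{-\eps/8}$. Similarly, $j_c$ is unpredictable if
$\tau_c(j_c)\le q^{-\eps/8}$.

\begin{lemma}
\label{lem:digits}
Choose $a$ and $c$ uniformly from $\{1,\ldots,L\}$, independently of each
other and of $(r,b)$. With probability at least $\gamma$, both $i_a$ and
$j_c$ are unpredictable.
\end{lemma}

\begin{proof}
Put $u_a=-\log_q\sigma_a(i_a)$ and $\beta=q^{-\eps L/2}$. Then
$q^{-\sum_a u_a}$ is the fraction of the neighbors of $b$ that have the
same address as $r$. Call an address \emph{popular} for $b$ if it is held
by more than a $\beta$ fraction of the neighbors of $b$. Each $b$ has at
most $1/\beta$ popular addresses.

For each address, split the vertices $b$ for which it is popular into as
few groups of size at most $s$ as possible. In total there are at most
$q^L+N/(\beta s)\le2q^L/\beta$ groups. A group together with the elements
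of $R$ at its address has at most $2s\le4N/q^L$ vertices. Since $E$ is
spread, the address of $r$ is popular for $b$ with probability at most
\[
(2q^L/\beta)\,(4q^{-L})^{1+\eps}\le32\,q^{-\eps L/2}\le1/8.
\]
Hence $\sum_a u_a\ge\eps L/2$ with probability at least $7/8$.

A digit has only $q$ values, so $\Pr[u_a>y]\le q^{1-y}$ for all $y$.
Integrating gives $\bbE\max(u_a-2,0)\le1/(q\ln q)\le\eps/64$. By Markov's
inequality, $\sum_a\max(u_a-2,0)\le\eps L/8$ with probability at least
$7/8$. If both events occur and $r$ has $\ell$ unpredictable digits, then
\[
\eps L/2\le\sum_a u_a\le\eps L/8+2\ell+\eps L/8,
\]
so $\ell\ge\eps L/8$. The same argument applies to $b$. Thus, with
probability at least $1/2$, both addresses have at least $\eps L/8$
unpredictable digits. The lemma follows because
$\frac12(\eps/8)^2=\gamma$.
\end{proof}

\subsection{Choosing the subgraph}

With $a$ and $c$ random as in Lemma~\ref{lem:digits}, let
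\[
Z=(a,\ c,\ i_{<a},\ j_{<c},\ \hat\sigma_a,\ \hat\tau_c).
\]
This variable has at most $V=L^2q^{2L}|\calN|^2$ values. For a value $z$
of positive probability, whose last two entries are $\hat\sigma$ and
$\hat\tau$, define
\[
e(z)=\Delta\bigl(\law(i_a,b\mid z),\ \hat\sigma\otimes\law(b\mid z)\bigr)
+\Delta\bigl(\law(r,j_c\mid z),\ \law(r\mid z)\otimes\hat\tau\bigr).
\]

\begin{lemma}
\label{lem:entropy}
$\bbE\,e(Z)\le4\xi$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to bound the mean of the first term by $2\xi$.
That mean equals $\bbE\,\Delta(\law(i_a\mid Z,b),\hat\sigma_a)$. For fixed
$a$ and $c$, conditioning on $(Z,b)$ is the same as conditioning on
$(b,i_{<a},\hat\tau_c)$, because $j_{<c}$ and $\hat\sigma_a$ are functions
of $(b,i_{<a})$. The variable $\hat\tau_c$ does not involve $a$. For each
$c$, the chain rule for mutual information (with natural logarithms)
therefore gives
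\[
\sum_{a=1}^{L}\mathrm{I}(i_a;\hat\tau_c\mid b,i_{<a})
\le\mathrm{H}(\hat\tau_c)\le\ln|\calN|.
\]
By Pinsker's and Jensen's inequalities,
\[
\bbE\,\Delta\bigl(\law(i_a\mid b,i_{<a},\hat\tau_c),\ \sigma_a\bigr)
\le\sqrt{\frac{\ln|\calN|}{2L}}\le\xi.
\]
Replacing $\sigma_a$ by $\hat\sigma_a$ adds at most $\xi$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm:mixing}.}
Let $\delta=32\xi/\gamma=0.08\,\gamma\eta$. Consider the values $z$ given
which $i_a$ and $j_c$ are both unpredictable with probability at least
$\gamma/2$. By Lemma~\ref{lem:digits}, these values have total
probability at least $\gamma/2$. The values with $e(z)>\delta$ have total
probability at most $\gamma/8$ by Lemma~\ref{lem:entropy}, and so do the
values with $\Pr[Z=z]<\gamma/(8V)$. Fix a value $z$ of the first kind
that is of neither of the other two kinds.

Given $Z=z$, the edge $(r,b)$ is uniform in a set $E_z\subseteq E$ with
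$|E_z|\ge\gamma|E|/(8V)$. Let
\[
S=\{i\mid\hat\sigma(i)\le q^{-\eps/8}+\xi\},
\qquad
T=\{j\mid\hat\tau(j)\le q^{-\eps/8}+\xi\},
\]
and let $E'$ consist of the edges of $E_z$ with $i_a\in S$ and
$j_c\in T$. This includes all edges of $E_z$ whose two digits are
unpredictable. Hence $|E'|\ge(\gamma/2)|E_z|$, and we may take
$\rho_0=\gamma^2/(16V)$.

All elements of $R'$ share the prefix $i_{<a}$, so the digit $i_a$ divides
$R'$ into at most $q$ intervals. These are its blocks. The digit $j_c$
defines the blocks of $B'$. For a uniform edge of $E'$, each block has
probability at most $(2/\gamma)(q^{-\eps/8}+\xi+\delta)\le\eta$, which is
the first statement.

For a uniform edge of $E_z$, the distribution of $(i_a,b)$ is within
$\delta$ of a product distribution. Passing to $E'$ conditions on an event
of probability at least $\gamma/2>\delta$. After conditioning both
distributions on this event, their distance is at most
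$2\delta/(\gamma/2)=0.32\,\eta$. The event is a condition on $i_a$
together with a condition on $b$, so the conditioned product distribution
is still a product. A distribution within $0.32\,\eta$ of a product is
within $0.96\,\eta$ of the product of its own marginals. Thus $I$ and $b$
are $\eta$-independent. The argument for $r$ and $J$ is symmetric. \qed

\section{Certificates for light crossings}
\label{sec:certificate}

Fix a quadrilateral $Q$ and a threshold $t$. Let $X\subseteq\Omega$ be a
set of red chords and $Y\subseteq\Omega$ a set of blue chords. We call
$(X,Y)$ a \emph{$t$-certificate} if $W(r,b)<t$ for all $r\in X$ and
$b\in Y$. This condition concerns all chords in $X$ and $Y$, including
those that are not part of the input.

\begin{theorem}[Certificate]
\label{thm:certificate}
There are constants $C$, $N_0$, and $\rho>0$, depending only on $w$ and
$\eps$, with the following property. Let $(R,B)$ be a grid of size at
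least $N_0$ in which every crossing has weight less than $t$, and let
$E\subseteq R\times B$ be $\eps$-spread. Then there is a $t$-certificate
$(X,Y)$ such that $X$ and $Y$ have complexity at most $C$ and
$|E\cap(X\times Y)|\ge\rho|E|$.
\end{theorem}

We prove the theorem in three steps. We define levels, construct a
surface that separates many random pairs, and then pass from random pairs
to edges of $E$.

\subsection{Lifted chords and levels}

Give a red chord $r$ the height $z_r(x)=w_r(x)$, and a blue chord $b$ the
height $z_b(x)=t-w_b(x)$. The \emph{lift} of a chord is the graph of its
height in $\bbR^3$. If $r$ and $b$ cross at $x$, then $W(r,b)<t$ if and
only if $z_r(x)<z_b(x)$.

Let $f$ be a polynomial on $\bbR^2\times\bbR$ of degree at most $D$, where
$D\ge1$. If $f(x,\cdot)$ is not identically zero, define
\[
\lev(x,z)=|\{y<z\mid f(x,y)=0\}|+|\{y\le z\mid f(x,y)=0\}|.
\]
Otherwise put $\lev(x,z)=0$. The level is an integer in $[0,2D]$ and is
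nondecreasing in $z$. If $f(x,\cdot)\not\equiv0$ and two heights $z<z'$
have the same level, then $f(x,\cdot)$ has no root in the closed interval
$[z,z']$. In that case $f$ has the same nonzero sign at $(x,z)$ and
$(x,z')$.

\begin{lemma}
\label{lem:changes}
Along the lift of any chord, the sign of $f$ changes at most $C_0D$ times,
where $C_0$ is an integer depending only on $w$. Moreover, the chord has
at most $C_1$ \emph{breakpoints} between which the level of its lift is
constant, where $C_1$ depends only on $w$ and $D$.
\end{lemma}

\begin{proof}
The height is a semialgebraic function of one variable, of constant
complexity. The chord therefore splits into $O(1)$ points and open
intervals such that, over each interval, the lift is continuous and lies
on an irreducible curve of degree $O(1)$ in the vertical plane through the
chord. By B\'ezout's theorem, $f$ either vanishes on that curve or has
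$O(D)$ zeros on it. This proves the first statement. For each
$\ell\in\{0,\ldots,2D\}$, the points of the chord at level $\ell$ are
defined by a formula whose size depends only on $w$ and $D$. They thus
form a bounded number of intervals, which proves the second statement.
\end{proof}

We now fix the constants, in the following order. Let
\[
g=120\,C_0,\qquad m=g^3,\qquad D=2g^2.
\]
Then $\binom{D+3}{3}-1\ge D^3/6\ge m^2$ and $2C_0D/m=1/30$. Let $C_1$ be
given by Lemma~\ref{lem:changes} for this $D$, and put
\[
\eta=\min\left\{\frac1m,\ \frac{1}{48D(C_1+1)}\right\}.
\]
Apply Theorem~\ref{thm:mixing} to $E$ with this $\eta$. This determines
$q$, $N_0$, and $\rho_0$, and gives $E'$, $R'$, $B'$, and their blocks.
Let $\nu$ be the uniform distribution on $E'$, and let $\pi$ be the
product of its two marginals.

\subsection{Separating a random pair}

\begin{lemma}
\label{lem:separate}
There is a polynomial $f$ of degree at most $D$ such that, with $x$
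denoting the crossing of $r$ and $b$,
\[
\bbE_{\pi}\bigl[\lev(x,z_b(x))-\lev(x,z_r(x))\bigr]\ge\frac13.
\]
\end{lemma}

\begin{proof}
All probabilities in this proof refer to $\pi$. Each block has probability
at most $\eta\le1/m$. By merging consecutive blocks greedily, we partition
each of $R'$ and $B'$ into at most $m$ intervals of probability at most
$2/m$, called \emph{groups}. Let $G$ and $H$ be the groups containing $r$
and $b$. For each of the at most $m^2$ values of $(G,H)$, consider the
conditional distribution of the red point $(x,z_r(x))$. Let $f$ be the
polynomial that Lemma~\ref{lem:ham} gives for these distributions.

Let $\chi$ and $\chi'$ be the signs of $f$ at $(x,z_r(x))$ and
$(x,z_b(x))$. Let $\tilde\chi$ be the sign of $f$ on the lift of $r$ over
its crossing with the first chord of $H$. Let $\tilde\chi'$ be the sign of
$f$ on the lift of $b$ over its crossing with the first chord of $G$. A
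fixed red chord meets the blue chords in order. By
Lemma~\ref{lem:changes}, its sign is thus constant within all but at most
$C_0D$ blue groups. Hence
\[
\Pr[\chi\ne\tilde\chi]\le2C_0D/m=1/30,
\qquad\text{and similarly}\qquad
\Pr[\chi'\ne\tilde\chi']\le1/30.
\]
Given $(G,H)$, the sign $\tilde\chi$ depends only on $r$, and
$\tilde\chi'$ depends only on $b$. They are therefore conditionally
independent. By the choice of $f$,
\[
\Pr[\tilde\chi=\tilde\chi'\ne0\mid G,H]
\le\max_{v=\pm1}\Pr[\tilde\chi=v\mid G,H]
\le\frac12+\Pr[\chi\ne\tilde\chi\mid G,H].
\]
Averaging over $(G,H)$, we obtain
$\Pr[\chi=\chi'\ne0]\le1/2+3/30=0.6$.

Next consider the event $f(x,\cdot)\equiv0$. Since $f\ne0$, all such
points $x$ lie in the zero set of one nonzero bivariate polynomial of
degree at most $D$. Distinct chords of $R'$ lie on distinct lines, so this
set contains at most $D$ of them. It meets each other red chord in at most
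$D$ points, and these points lie on at most $D$ chords of $B'$. Every
chord has probability at most $\eta$, so the event has probability at most
$2D\eta\le0.05$.

By assumption, $z_r(x)<z_b(x)$ for every pair in the grid. The difference
of the two levels is therefore a nonnegative integer. It can be zero only
if $\chi=\chi'\ne0$ or $f(x,\cdot)\equiv0$. So it is at least $1$ with
probability at least $0.35$.
\end{proof}

\subsection{From random pairs to edges: Proving Theorem~\ref{thm:certificate}}

Fix $f$ as in Lemma~\ref{lem:separate}. For a block $I$ of $R'$, let
$\Sigma_I$ be the closed part of $Q$ between the first and last chords of
$I$. These regions are convex and pairwise disjoint, and every blue chord
meets each of them. Define $\Sigma_J$ in the same way for the blocks $J$
of $B'$. For an arbitrary red chord $r$ and blue chord $b$, let
\[
\lambda(r,J)=\max_{y\in r\cap\Sigma_J}\lev(y,z_r(y)),
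\qquad
\lambda'(I,b)=\min_{y\in b\cap\Sigma_I}\lev(y,z_b(y)).
\]
For blocks $I$ and $J$ and an integer $0\le\ell<2D$, define
\begin{align*}
X_{I,J,\ell}&=\{\text{red chords }r\mid r\subseteq\Sigma_I,\ \lambda(r,J)\le\ell\},\\
Y_{I,J,\ell}&=\{\text{blue chords }b\mid b\subseteq\Sigma_J,\ \lambda'(I,b)>\ell\}.
\end{align*}
Both sets are defined by formulas whose size depends only on $w$ and $D$.
Their real parameters are $Q$, $t$, the coefficients of $f$, and the four
chords bounding $\Sigma_I$ and $\Sigma_J$. Hence their complexity is at
most a constant $C$.

Each pair $(X_{I,J,\ell},Y_{I,J,\ell})$ is a $t$-certificate. Indeed, the
crossing $x$ of $r\in X_{I,J,\ell}$ and $b\in Y_{I,J,\ell}$ lies in
$\Sigma_I\cap\Sigma_J$. Thus $\lev(x,z_r(x))\le\ell<\lev(x,z_b(x))$, which
implies $z_r(x)<z_b(x)$.

It remains to show that one of these certificates contains many edges. For
a random pair $(r,b)$, let $I$ and $J$ now denote the blocks containing
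$r$ and $b$, and let $x$ be their crossing. We have
$\lambda(r,J)=\lev(x,z_r(x))$ unless $\Sigma_J$ contains a breakpoint of
$r$. Under $\pi$, the block $J$ is independent of $r$, so this exception
has probability at most $C_1\eta$. The same holds for $\lambda'$. Since
levels lie in $[0,2D]$, Lemma~\ref{lem:separate} gives
\[
\bbE_\pi[\lambda'(I,b)]-\bbE_\pi[\lambda(r,J)]\ge\frac13-4DC_1\eta.
\]
The first expectation depends only on the distribution of $(I,b)$, and the
second only on that of $(r,J)$. By Theorem~\ref{thm:mixing}, replacing
$\pi$ by $\nu$ changes each by at most $2D\eta$. Therefore
\[
\bbE_\nu[\lambda'(I,b)-\lambda(r,J)]
\ge\frac13-4D(C_1+1)\eta\ge\frac14.
\]
It follows that at least $|E'|/(8D)$ edges satisfy
$\lambda(r,J)<\lambda'(I,b)$. Such an edge belongs to
$X_{I,J,\ell}\times Y_{I,J,\ell}$ for $\ell=\lambda(r,J)$. There are at
most $2Dq^2$ certificates, so one of them contains at least $\rho|E|$
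edges, where $\rho=\rho_0/(16D^2q^2)$. \qed

\section{Finding the heaviest crossing}
\label{sec:algorithm}

We now turn Theorem~\ref{thm:certificate} into an algorithm. The
certificates appear only in the analysis, and the algorithm never computes
them.

\subsection{Algorithm description}
\label{subsec:description}

A grid is a \emph{square of order $p$} if $|R|=|B|=p$. A grid with $p\ge1$
chords of one color and $p'\ge p$ of the other is covered by
$\lceil p'/p\rceil\le2p'/p$ squares of order $p$, and
\begin{equation}
\label{equ:squares}
\lceil p'/p\rceil\,p^{1+2\eps}\le2\,(p')^{1+2\eps}.
\end{equation}
It is thus enough to handle a square $(R,B)$ of order $n$. Let $M$ be a
sufficiently large constant. If $n<2M$, we examine all crossings.
Otherwise we do the following.

\begin{enumerate}
\item View $R$ and $B$ as point sets in $\Omega$, and apply
Lemma~\ref{lem:partition} to each, with the constant $C$ of
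Theorem~\ref{thm:certificate}. Intersect every cell with $\Omega$.

\item Choose one \emph{representative} chord from each class. Let $t_0$ be
the maximum weight of a crossing of two representatives.

\item Form a bipartite graph $\Gamma$ on the classes. A red class and a
blue class are adjacent if their cells contain chords $r$ and $b$ with
$W(r,b)>t_0$. This takes a constant number of first-order tests.

\item By exhaustive search, find sets $U_1,U_2,\ldots$ of classes such
that every edge of $\Gamma$ has both endpoints in some $U_i$ and
\begin{equation}
\label{equ:cover}
\sum_i|U_i|^{1+2\eps}\le M^{1+2\eps}/64.
\end{equation}

\item For each $U_i$ containing both colors, take the subgrid formed by
the chords in its classes, cover it by squares as above, and solve these
recursively. Return the heaviest crossing found here or in Step~2.
\end{enumerate}

Step~4 takes constant time because $\Gamma$ has at most $2M$ vertices. The
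next subsection shows that it succeeds.

\begin{lemma}
\label{lem:cover}
If $M$ is sufficiently large in terms of $w$ and $\eps$, then the edges of
$\Gamma$ always have a cover satisfying~\eqref{equ:cover}.
\end{lemma}

\subsection{Algorithm correctness: Proving Lemma~\ref{lem:cover}}

The implicit constants in this subsection do not depend on $M$. Let $d$
and $A$ be the constants of Lemma~\ref{lem:partition}.

\begin{lemma}
\label{lem:small}
Let $U$ be a set of classes. If some $E\subseteq\Gamma[U]$ is
$\eps$-spread on $U$, then $|U|=O(M^{1-1/d})$.
\end{lemma}

\begin{proof}
We may assume $|U|\ge N_0$. Since $\Gamma$ is finite, there is $t>t_0$
such that the two cells of every edge of $\Gamma$ contain chords whose
crossing has weight at least $t$. The representatives of $U$ form a grid
in which all crossings have weight less than $t$.
Theorem~\ref{thm:certificate} gives a $t$-certificate $(X,Y)$ that
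contains the representatives of at least $\rho|E|$ edges of $E$.

Call a red class \emph{split} if one of the polynomials defining $X$ does
not have constant sign on its cell. Define split blue classes using $Y$.
By Lemma~\ref{lem:partition}, the number $h$ of split classes in $U$ is at
most $2CAM^{1-1/d}$.

Consider an edge whose representatives lie in $X\times Y$. If neither of
its classes were split, its two cells would be contained in $X$ and $Y$.
All pairs from these cells would then have weight less than $t$,
contradicting the choice of $t$. So the split classes are incident to at
least $\rho|E|$ edges. Lemma~\ref{lem:touch} yields
$\rho\le8(h/|U|)^\eps$, that is, $|U|\le(8/\rho)^{1/\eps}h$.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:cover}.}
We build a cover greedily. Let $E_i$ be the set of edges of $\Gamma$ not
covered before round $i$. While $E_i\ne\emptyset$, choose a nonempty set
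$U_i$ of classes that maximizes $|E_i[U]|/|U|^{1+\eps}$.

Comparing $U_i$ with its subsets shows that $E_i[U_i]$ is $\eps$-spread on
$U_i$. Hence $|U_i|=O(M^{1-1/d})$ by Lemma~\ref{lem:small}. Comparing
$U_i$ with the set of all classes gives
\[
|U_i|^{1+\eps}\le(2M)^{1+\eps}\,\frac{|E_i|-|E_{i+1}|}{|E_i|}.
\]
As $|E_1|\le M^2$, the fractions on the right sum to at most
$\sum_{j\le M^2}1/j=O(\log M)$. Consequently,
\[
\sum_i|U_i|^{1+2\eps}
\le\max_i|U_i|^{\eps}\cdot\sum_i|U_i|^{1+\eps}
=O\bigl(M^{1+2\eps-\eps/d}\log M\bigr).
\]
For sufficiently large $M$ this implies~\eqref{equ:cover}. \qed

\paragraph{Wrapping things up.}
A crossing heavier than $t_0$ has its two classes adjacent in $\Gamma$,
and so it belongs to one of the recursive subproblems. Hence the algorithm
returns a heaviest crossing.

The subgrid of $U_i$ has at most $4n|U_i|/M$ chords. Let $n_1,n_2,\ldots$
be the orders of all squares created in Step~5. By \eqref{equ:squares},
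\eqref{equ:cover}, and $\eps\le1/2$,
\[
\sum_j n_j^{1+2\eps}
\le\sum_i2\left(\frac{4n|U_i|}{M}\right)^{1+2\eps}
\le\frac12\,n^{1+2\eps}.
\]
In particular, $n_j<n$ for all $j$. The work outside the recursive calls
is $O(n)$, so by induction the running time is $O(n^{1+2\eps})$. Together
with Lemma~\ref{lem:grids}, this solves the general problem in
$O((n\log^2n)^{1+2\eps})$ time. Rescaling $\eps$ proves
Theorem~\ref{thm:main}.

\section{Applications}
\label{sec:applications}

Each application involves two straight-line planar maps of size $O(n)$.
The open edges of one are the red segments, and those of the other are the
blue segments. A vertex of their overlay is either a crossing or one of
the $O(n)$ vertices of the two maps. We use the standard deterministic
$O(n\log n)$-time algorithms for convex hulls in $\bbR^3$, Voronoi
diagrams, triangulation, and batched planar point location~\cite{PS}.

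\subsection{Width and penetration depth}

The \emph{width} of a set in $\bbR^3$ is the smallest distance between two
parallel planes that enclose it. The \emph{penetration depth} of two
convex polytopes is the length of a shortest translation of one that makes
their interiors disjoint.

\begin{corollary}
The penetration depth of two full-dimensional convex polytopes in $\bbR^3$
with $n$ vertices in total, and the width of $n$ points in $\bbR^3$, can
be computed in $O(n^{1+\eps})$ deterministic time.
\end{corollary}

\begin{proof}
Let $P_1$ and $P_2$ be the polytopes, let $K=P_1+(-P_2)$ be the Minkowski
sum, and write $h_K(u)=\max_{p\in K}\langle p,u\rangle$. The interiors of
$P_1$ and $P_2+v$ meet exactly when $v$ is interior to $K$. The
penetration depth is therefore $\max\{0,\min_u h_K(u)/\|u\|\}$, where $u$
ranges over the outer facet normals of $K$.

We have $h_K=h_{P_1}+h_{-P_2}$, and the normal fan of $K$ is the common
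refinement of the normal fans of $P_1$ and $-P_2$. Intersect these two
fans with each of the six planes $u_i=\pm1$. In each plane we get two maps
of size $O(n)$, and the vertices of the six overlays represent all facet
normals of $K$. We evaluate the vertices of the individual maps by point
location. Along an edge of either map, the corresponding support function
equals $\langle p,u\rangle$ for a fixed vertex $p$. Give that edge the
weight $-\langle p,u\rangle/\|u\|$. A crossing $u$ then has weight
$-h_K(u)/\|u\|$, and Theorem~\ref{thm:main} applies.

A coplanar point set has width $0$. Otherwise, let $P$ be its convex hull
and $K=P+(-P)$. The width is $\min_{\|u\|=1}h_K(u)$. This is the distance
from the origin to the boundary of $K$, which is the penetration depth of
$P$ with itself.
\end{proof}

\subsection{Minimum-width annulus}

For a finite set $P$ in the plane, the thinnest annulus with center $x$
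that contains $P$ has width
\[
\omega(x)=\max_{p\in P}\|x-p\|-\min_{p\in P}\|x-p\|.
\]
As usual, a strip counts as an annulus centered at infinity.

\begin{corollary}
A minimum-width annulus containing $n$ given points in the plane can be
computed in $O(n^{1+\eps})$ deterministic time.
\end{corollary}

\begin{proof}
Take the nearest-point and farthest-point Voronoi diagrams. On a closed
cell of their overlay, $\omega(x)=\|x-p'\|-\|x-p\|$ for fixed
$p,p'\in P$. For $\alpha\ge0$, the inequality $\omega(x)\ge\alpha$ is
equivalent there to
\[
\|x-p'\|^2-\|x-p\|^2-\alpha^2\ge2\alpha\|x-p\|.
\]
The left side is affine in $x$ and the right side is convex. Hence
$\omega$ is quasiconcave on the cell, which is convex. Its minimum over
the intersection of the cell with a large square is thus attained at an
overlay vertex or on the boundary of the square. As $\|x\|\to\infty$, the
difference between $\omega(x)$ and the extent of $P$ in direction
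$x/\|x\|$ tends to $0$ uniformly. So the optimum is either a narrowest
strip, which can be found in $O(n\log n)$ time~\cite{HT}, or an annulus
centered at an overlay vertex.

We evaluate the Voronoi vertices by point location. An edge bounding the
nearest-point region of $p$ gets the weight $\|x-p\|$, and an edge
bounding the farthest-point region of $p'$ gets the weight $-\|x-p'\|$. A
crossing $x$ has weight $-\omega(x)$, so Theorem~\ref{thm:main} finds the
best one.
\end{proof}

\subsection{Biggest stick}

\begin{corollary}
Given a simple polygon $P$ with $n$ vertices, no three collinear, a
longest segment contained in $P$ can be computed in $O(n^{1+\eps})$
deterministic time.
\end{corollary}

\begin{proof}
We follow the reduction of~\cite{CS,AST}. A longest segment contains two
vertices of $P$. Otherwise it can be rotated slightly in both directions
about its only vertex, or about any of its points if it contains no
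vertex. Its length is then a positive combination of one or two secant
functions of the angle. This is strictly convex and has no local maximum.

Using a triangulation, find a diagonal $e$ that divides $P$ into polygons
$P_1$ and $P_2$ with at most $2n/3+O(1)$ vertices each, and solve both
recursively. The longest segment through a given endpoint of $e$ can be
found in $O(n\log n)$ time by an angular sweep of its visibility polygon.
It remains to consider segments that cross the interior of $e$.

Take $e$ vertical and represent a line $y=ax+c$ by the point $(a,c)$. For
a line crossing the interior of $e$, let $s_i$ be its maximal segment in
$P_i$ that starts on $e$. Chazelle and Guibas~\cite{CG} showed that
classifying these lines by the edge of $P_i$ that they hit first gives a
straight-line convex subdivision $\mathcal M_i$ of size $O(n)$, which can
be computed in $O(n\log n)$ time. If $s_i$ contains a vertex of $P_i$, its
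line lies on an edge or a vertex of $\mathcal M_i$. If $s_i$ contains two
vertices, its line is a vertex of $\mathcal M_i$. Along an open edge of
$\mathcal M_i$, the segment $s_i$ thus contains a single fixed vertex, and
it ends at that vertex or on a fixed edge of $P_i$. Its length is a
semialgebraic function of constant complexity, which we use as the weight.

The line of an optimal segment crossing $e$ is therefore a vertex of
$\mathcal M_1$, a vertex of $\mathcal M_2$, or a crossing of their edges.
Each vertex is evaluated by $O(1)$ ray-shooting queries, which take
$O(\log n)$ time each after $O(n\log n)$ preprocessing~\cite{CG}.
Theorem~\ref{thm:main} handles the crossings. The balanced recursion takes
$O(n^{1+\eps})$ time in total.
\end{proof}

\subsection{Polyhedral terrains}

\begin{corollary}
Let $F$ and $G$ be continuous piecewise linear functions on two planar
triangulations of total size $n$. The maximum and the minimum of $F-G$
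over their common domain can be computed in $O(n^{1+\eps})$ deterministic
time. In particular, we can compute the $L_\infty$ distance between two
polyhedral terrains, and decide whether one lies above the other, within
this time.
\end{corollary}

\begin{proof}
On the intersection of two triangles, $F-G$ is linear, so its maximum is
attained at a vertex of the overlay. Evaluate the original vertices by
point location, and apply Theorem~\ref{thm:main} with the red weights $F$
and the blue weights $-G$. For the minimum, exchange $F$ and $G$.
\end{proof}

\end{document}
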